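# Highly connected digraphs have highly connected orientations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jackson and Thomassen conjectured in 1989 that every $2k$-strong digraph has a spanning $k$-strong oriented subdigraph. It has been open, even for $k=2$, whether any function of $k$ can replace $2k$. We prove that $50000k^2$ suffices. For undirected graphs, where the best known bound was quadratic, we prove that every $216k$-connected graph has a $k$-strong orientation. This is optimal up to the constant. We also obtain a linear bound in Kriesell's problem on removable spanning trees.

## 1. Introduction

Graphs are finite and simple. Digraphs have no loops or parallel arcs, but may contain *digons*, that is, pairs of opposite arcs. A digraph without digons is *oriented*. A digraph is *$k$-strong* if it has more than $k$ vertices and remains strongly connected after the deletion of any set of fewer than $k$ vertices.

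**Conjecture** (Jackson and Thomassen [16]). Every $2k$-strong digraph has a spanning $k$-strong oriented subdigraph.

Let $g(k)$ be the least integer, if one exists, such that every $g(k)$-strong digraph has a spanning $k$-strong oriented subdigraph. Let $f(k)$ be the least integer such that every $f(k)$-connected graph has a $k$-strong orientation. Then $2k\le f(k)\le g(k)$.

### Previous results

The conjecture holds for $k=1$ by Boesch and Tindell [3]. Jackson [12] proved its analogue for arc-connectivity.

For general digraphs, even the existence of $g(2)$ was open; see [2, 19]. Bounds were known for special classes, including locally semicomplete digraphs [11], extended semicomplete digraphs [20], split digraphs [19], and digraphs with large degrees [2].

For graphs, Jordán [14] proved $f(2)\le18$ and Thomassen [17] proved $f(2)=4$. Garamvölgyi, Jordán, Király and Villányi [10] proved $f(k)\le320k^2$. The best previous bounds are due to Bai, Bang-Jensen and Yan [1]:
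$$f(k)\le \frac{25k^2+41k-16}{2}\quad(k\ge3),\qquad f(k)\le(8+o(1))k^2 .$$
They also proved that connectivity $tk(k+1)$ forces $t$ edge-disjoint spanning $k$-connected subgraphs. For Kriesell's problem, they showed that connectivity $k(k+1)+2$ forces a spanning tree whose edge deletion leaves a $k$-connected graph. The proofs in [1, 10] pack rigid subgraphs, and such packings require quadratic connectivity.

### New results

**Theorem 1.** Every $50000k^2$-strong digraph has a spanning $k$-strong oriented subdigraph.

**Theorem 2.** Every $216k$-connected graph has a $k$-strong orientation.

**Theorem 3.** Every $(8t+2)(2t+2)k$-connected graph has $t$ edge-disjoint spanning $k$-connected subgraphs. In particular, every $108k$-connected graph $G$ has a spanning tree $T$ such that $G-E(T)$ is $k$-connected.

Thus $g(k)$ exists for every $k$, and $f(k)=\Theta(k)$. We do not obtain the conjectured value $2k$, and we leave open whether $g(k)$ is linear.

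### Method

One ingredient echoes an idea from Yuster's work [18] on spanning bipartite subgraphs, which refines a method of Delcourt and Ferber [4]. Yuster divides a graph into parts of two kinds: singletons, which send out stars, and large parts, which send out matchings. Deleting a vertex destroys at most one edge of a matching. One can therefore discard a constant fraction of the connecting edges in order to impose a global condition.

We apply a similar division to the sides of all separations at once. We first reserve a star at every vertex, which takes care of singletons. All other sets can then be served by arcs with distinct, or nearly distinct, tails (Lemma 5). For digraphs, we go on to confine the digons to a bounded number of matchings, and then discard one arc of each digon. Our main tool is uncrossing, which costs no factor $\log n$.

We use several other known ideas. Lemmas 6 and 7 adapt the degree-bounded rounding of Fukunaga, Nutov and Ravi [9], which builds on Jain [13] and Singh and Lau [15]. Lemma 9 uses a variant of the Dilworth truncation. The count matroid in Section 5 comes from Frank [7]. Orienting two subgraphs towards and away from a common root set is an idea of [10].

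## 2. Notation and standard tools

An *arc* on $V$ is an ordered pair $uv$ of distinct vertices, with tail $u$ and head $v$. For an arc set $A$, we write $d_A^+$ and $d_A^-$ for its out- and in-degrees, $\mathbf 1_A$ for its indicator vector, and $A^{-1}$ for the set of reversed arcs. For a vector $x$ we write $x(Z)=\sum_{a\in Z}x(a)$. Vectors defined on an arc set are extended by zero.

A *separation* is a partition $(X,S,Y)$ of $V$ with $X,Y\neq\emptyset$; the set $S$ may be empty. A digraph with more than $k$ vertices is $k$-strong if and only if every separation with no arc from $X$ to $Y$ has $|S|\ge k$.

We use Menger's theorem and the following classical results; see [8].

**(T1) Balanced orientations.** Every graph has an orientation in which each vertex of degree $d$ has in- and out-degree at least $\lfloor d/2\rfloor$.

**(T2) Submodular flows** (Edmonds and Giles [6]). Let $(V,A)$ be a digraph and $c$ an integer-valued submodular function on the subsets of $V$. Suppose that some $y\in[0,1]^A$ satisfies
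$$y(\text{arcs leaving }Z)-y(\text{arcs entering }Z)\le c(Z)\qquad(\emptyset\ne Z\subsetneq V).$$
Then some $y\in\{0,1\}^A$ satisfies the same inequalities.

**(T3) Count matroids** (Edmonds [5]). Let $\beta$ be an integer-valued nondecreasing submodular set function that is nonnegative on nonempty sets. The sets $I$ such that $|Z|\le\beta(Z)$ for every nonempty $Z\subseteq I$ are the independent sets of a matroid. The rank of a set $Z$ is the minimum of $|Z_0|+\sum_{j=1}^m\beta(Z_j)$ over partitions $Z=Z_0\cup Z_1\cup\dots\cup Z_m$ with $m\ge0$ and $Z_1,\dots,Z_m$ nonempty.

**(T4) Matroid intersection** (Edmonds [5]). For two matroids on $E$, the maximum size of a common independent set is $\min_{Z\subseteq E}\bigl(\operatorname{rk}_1(Z)+\operatorname{rk}_2(E\setminus Z)\bigr)$.

**(T5) Gale's theorem.** Consider a network with nonnegative integer capacities and integer supplies summing to zero. Suppose that the supply of every node set is at most the capacity leaving it. Then there is an integer flow whose net outflow at each node equals its supply.

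## 3. Covers

Fix a set $R\subseteq V$ of $r\ge1$ *roots* and a weight function $w:V\to\{1,2,\dots\}$. Put
$$W=w(R),\qquad s=\lceil W/\min w\rceil .$$
We always assume that $w(v)\le W$ for all $v$.

A *pair* $P=(X,S)$ consists of disjoint subsets of $V$ with $X\ne\emptyset$. Its *inner set* is $X_P=X$ and its *outer set* is $X_P^+=X\cup S$. Let $\delta(P)$ be the set of all arcs with tail in $X$ and head outside $X\cup S$. The *demand* of $P$ is
$$p(P)=w(R\setminus X)-w(S).$$
Directly from this definition,
$$p(P)\le W-|S|,\qquad\text{and}\qquad p(P)>0\ \Longrightarrow\ |S|\le s-1\ \text{ and }\ X\cup S\ne V. \tag{1}$$

A nonnegative vector $x$ on the arcs is a *$w$-cover* if $x(\delta(P))\ge p(P)$ for every pair $P$. A pair is *tight* if equality holds. An arc set is a $w$-cover if its indicator vector is. When $w\equiv1$ we speak of a *unit cover*. Comparing demands gives the following scaling rule:
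$$\text{if $w=\lambda$ on $R$, $w\le\lambda$ on $V$, and $x$ is a $w$-cover, then $x/\lambda$ is a unit cover.} \tag{2}$$

If $X_P\cap X_Q\ne\emptyset$, define $P\wedge Q$ by intersecting the inner sets and intersecting the outer sets. Define $P\vee Q$ by taking unions.

**Lemma 4.** Let $P,Q$ be tight for a $w$-cover $x$, with $X_P\cap X_Q\neq\emptyset$. Then $P\wedge Q$ and $P\vee Q$ are tight, and
$$\mathbf 1_{\delta(P\wedge Q)}+\mathbf 1_{\delta(P\vee Q)}=\mathbf 1_{\delta(P)}+\mathbf 1_{\delta(Q)}$$
on every arc where $x$ is positive.

*Proof.* Since $p(P)=W-w(R\cap X_P)+w(X_P)-w(X_P^+)$, we have $p(P\wedge Q)+p(P\vee Q)=p(P)+p(Q)$.

An arc in one of $\delta(P\wedge Q)$, $\delta(P\vee Q)$ lies in at least one of $\delta(P)$, $\delta(Q)$. An arc in both of the former lies in both of the latter. So the displayed relation holds with "$\le$" on every arc. Hence
$$p(P)+p(Q)\le x(\delta(P\wedge Q))+x(\delta(P\vee Q))\le x(\delta(P))+x(\delta(Q))=p(P)+p(Q).$$
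Equality holds throughout, which gives both assertions. ∎

The next lemma resembles the division into stars and matchings.

**Lemma 5.** Let $z$ be a nonnegative integer vector, and let $F$ be an inclusion-minimal arc set such that $z+\mathbf 1_F$ is a $w$-cover.

(a) Every vertex satisfies $d_F^+(v)\le W$.

(b) Suppose that $z(\delta(P))\ge p(P)$ whenever $|X_P|=1$. Then $d_F^+(v)\le w(v)$ for $v\notin R$, and $d_F^+(v)=0$ for $v\in R$.

*Proof.* Let $v$ have $d_F^+(v)>0$. By minimality and integrality, each arc $a\in F$ with tail $v$ lies in $\delta(P_a)$ for some tight pair $P_a$. All these inner sets contain $v$. By Lemma 4, the meet $P=(X,S)$ of the $P_a$ is tight. The set $\delta(P)$ contains every arc of $F$ with tail $v$.

If $X=\{v\}$, then $d_F^+(v)=p(P)-z(\delta(P))\le W$. Under the hypothesis of (b), this case cannot occur.

Otherwise $P'=(X\setminus\{v\},S\cup\{v\})$ is a pair, and $\delta(P')$ is obtained from $\delta(P)$ by removing the arcs with tail $v$. Therefore
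$$p(P')\le (z+\mathbf 1_F)(\delta(P'))\le p(P)-d_F^+(v).$$
Finally, $p(P)-p(P')$ equals $w(v)$ if $v\notin R$, and equals $0$ if $v\in R$. ∎

We next bound the number of linearly independent tight constraints.

**Lemma 6.** Let $U$ be an arc set whose arcs have $h$ distinct heads. Let $z$ be a nonnegative integer vector and $x$ a positive vector on $U$, such that $z+x$ is a $w$-cover. Let $\rho$ be the dimension of the span of the vectors $a_P=\mathbf 1_{\delta(P)\cap U}$, where $P$ ranges over the tight pairs. There is a number $J$ with $0\le J\le x(U)$ such that:

(a) $\rho\le 2sJ+h$;

(b) if $x(a)<1/2$ for all $a\in U$, then $\rho\le|U|-J$.

*Proof.* We may assume $\rho>0$. Write $P\le Q$ if $X_P\subseteq X_Q$ and $X_P^+\subseteq X_Q^+$. Call a family of pairs *laminar* if any two members are comparable or have disjoint inner sets.

*A laminar basis.* Let $\Lambda$ be the span in the statement. Subfamilies of the vectors $a_P$ span only finitely many proper subspaces of $\Lambda$. We can therefore choose positive coefficients $y^0_P$, one for each tight pair, such that $c=\sum y_P^0a_P$ lies in none of these subspaces.

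Among the nonnegative vectors $y$ on the tight pairs with $\sum y_Pa_P=c$ and $\sum y_P=\sum y_P^0$, choose one maximizing
$$\sum y_P\bigl(|X_P|+|X_P^+|\bigr)^2 .$$
Suppose its support contains incomparable $P,Q$ whose inner sets meet. Subtract a small $\varepsilon$ from $y_P$ and $y_Q$, and add it to $y_{P\wedge Q}$ and $y_{P\vee Q}$. This preserves the constraints by Lemma 4, and increases the objective by strict convexity. So the support is laminar. By the choice of $c$, its vectors span $\Lambda$. Hence there is a laminar family $\mathcal L$ of $\rho$ tight pairs whose vectors $a_P$ are linearly independent.

*New and lost arcs.* The order $\le$ makes $\mathcal L$ a rooted forest. The children of $P$ are the maximal members strictly below $P$, and they have disjoint inner sets. Let $X_P^*$ be $X_P$ minus the inner sets of its children. The sets $X_P^*$ are pairwise disjoint.

Write $U_P=\delta(P)\cap U$. For $P\in\mathcal L$, the number $x(U_P)=p(P)-z(\delta(P))$ is a positive integer. In particular $p(P)>0$, so $|X_P^+\setminus X_P|\le s-1$ by (1).

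With $C$ ranging over the children of $P$, the sets $U_C$ are disjoint. Define
$$\operatorname{new}(P)=U_P\setminus\bigcup_CU_C,\qquad \operatorname{lost}(P)=\Bigl(\bigcup_CU_C\Bigr)\setminus U_P .$$
By linear independence, these sets are not both empty. Every arc of $\operatorname{new}(P)$ has its tail in $X_P^*$, so the sets $\operatorname{new}(P)$ are pairwise disjoint. The number
$$\gamma(P)=x(U_P)-\sum_Cx(U_C)=x(\operatorname{new}(P))-x(\operatorname{lost}(P))$$
is an integer. Put $\gamma^+=\max(\gamma,0)$ and $J=\sum_{P\in\mathcal L}\gamma^+(P)$. Since $\gamma^+(P)\le x(\operatorname{new}(P))$, we have $J\le x(U)$.

*Proof of (a).* A member with no lost arc has $\gamma\ge1$, so there are at most $J$ such members. They include all leaves. Hence at most $J$ members have two or more children.

It remains to count the members that have exactly one child and have a lost arc. The members with exactly one child split into maximal chains $P_1<\dots<P_j$, where $P_{i-1}$ is the child of $P_i$. The child $P_0$ of $P_1$ is a leaf or has at least two children. So there are at most $2J$ chains.

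An arc lost at $P_i$ has its head in $X_{P_i}^+\setminus X_{P_{i-1}}^+$. Along one chain these sets are disjoint, and they are contained in
$$\bigl(X_{P_j}^+\setminus X_{P_j}\bigr)\cup X_{P_1}^*\cup\dots\cup X_{P_j}^* .$$
The first set in this union has at most $s-1$ elements. Over all chains, the sets $X_{P_i}^*$ together contain at most $h$ heads of arcs of $U$. Therefore
$$\rho\le J+J+2J(s-1)+h=2sJ+h.$$

*Proof of (b).* The sum of all $\gamma(P)$ equals the sum of $x(U_P)$ over the maximal members, so it is nonnegative. Hence at most $J$ members have $\gamma<0$. A member with no new arc has $\gamma<0$, so at least $\rho-J$ members have a new arc. These include every member with $\gamma>0$.

Since $x<1/2$ on $U$, each member with a new arc satisfies $|\operatorname{new}(P)|\ge2\gamma^+(P)+1$. Summing gives $|U|\ge2J+(\rho-J)$. ∎

The following lemma will leave room for the reserved stars.

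**Lemma 7.** Let $(V,E)$ be a $K$-strong digraph with $K\ge W$, and let $O\subseteq E$. There is a set $A\subseteq E\setminus O$ such that $O\cup A$ is a $w$-cover and every vertex satisfies
$$d_A^+(v)\le W,\qquad d_A^-(v)\le\frac{2W}{K}\,d^-_{E\setminus O}(v)+2s+2 .$$

*Proof.* First, $\frac WK\mathbf 1_E$ is a $w$-cover. Indeed, let $P=(X,S)$ have positive demand. By (1) there is a vertex outside $X\cup S$. By Menger's theorem there are $K$ internally disjoint paths to it from a vertex of $X$. At least $K-|S|$ of them avoid $S$, and each of these uses an arc of $\delta(P)$. Finally,
$$\tfrac WK(K-|S|)\ge W-|S|\ge p(P).$$

Put $b(v)=\frac{2W}{K}d^-_{E\setminus O}(v)$. We maintain disjoint sets $A,U\subseteq E\setminus O$ for which the following system has a solution $x\in[0,1]^U$:

- $\mathbf 1_{O\cup A}+x$ is a $w$-cover;
- $d_A^-(v)+2\sum_{uv\in U}x(uv)\le b(v)$ for every head $v$ of an arc of $U$.

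Initially $A=\emptyset$, $U=E\setminus O$, and $x\equiv W/K$ is a solution. While $U\ne\emptyset$, take an extreme point $x$ of the solution polytope and apply the first applicable step.

1. If $x(a)=0$ for some $a\in U$, delete $a$ from $U$.
2. If $x(a)\ge1/2$ for some $a\in U$, move $a$ to $A$.
3. Otherwise, choose a vertex $v$ with $1\le d_U^-(v)\le2s+2$, and move all arcs of $U$ entering $v$ to $A$.

To see that the vertex in step 3 exists, apply Lemma 6 with $z=\mathbf 1_{O\cup A}$. As $x$ is an extreme point with $0<x<1/2$, we have $|U|\le\rho+h$. Part (b) gives $J\le h$. Part (a) then gives $|U|\le(2s+2)h$, as required.

Each step shrinks $U$, and the restriction of $x$ remains a solution. When the last arc of $U$ entering a vertex $v$ is removed, we have $d_A^-(v)\le b(v)+2s+2$. This in-degree never changes again.

At the end $O\cup A$ is a $w$-cover. Replace $A$ by a minimal subset with this property, and apply Lemma 5(a). ∎

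## 4. Digraphs

We first show that two sufficiently redundant covers can be made almost disjoint.

**Lemma 8.** Let $\lambda>12r$, and let $E_1,E_2$ be arc sets such that each $\frac1\lambda\mathbf 1_{E_i}$ is a unit cover. There are unit covers $B_1\subseteq E_1$ and $B_2\subseteq E_2$ such that $d^-_{B_1\cap B_2}(v)\le2$ for every vertex $v$.

*Proof.* Put $\theta=2/\lambda<1$. Start with $U=E_1\cap E_2$ and $B_i=E_i\setminus U$. We maintain the existence of a vector $x\in[0,\theta]^U$ such that
$$\mathbf 1_{B_1}+x\qquad\text{and}\qquad \mathbf 1_{B_2}+(\theta\mathbf 1_U-x)$$
are unit covers. Initially $x\equiv1/\lambda$ works. While $U\neq\emptyset$, take an extreme point $x$ of this polytope.

If some arc has $x(a)=0$, move it from $U$ to $B_2$. If some arc has $x(a)=\theta$, move it from $U$ to $B_1$.

Otherwise $0<x<\theta$ on $U$, so the tight constraints of the two covers together have rank $|U|$. Apply Lemma 6(a) to each cover, with $w\equiv1$ and $s=r$. If the arcs of $U$ have $h$ distinct heads, then
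$$|U|\le\bigl(2r\,x(U)+h\bigr)+\bigl(2r(\theta|U|-x(U))+h\bigr)=\frac{4r}{\lambda}|U|+2h<\frac{|U|}3+2h .$$
Thus $|U|<3h$, and some vertex $v$ is the head of exactly one or two arcs of $U$. Remove these arcs from $U$ and add them to both $B_1$ and $B_2$.

In each case $U$ shrinks and the restriction of $x$ remains feasible. Only the last operation adds arcs to $B_1\cap B_2$, and it is applied at most once for each $v$. When $U$ is empty, $B_1$ and $B_2$ are as required. ∎

The *digon graph* of a digraph is the undirected graph on the same vertices with one edge for each digon. If it has bounded degree, the digons can be oriented at the cost of a constant factor in connectivity.

**Lemma 9.** Let $q$ and $\Delta$ be positive integers, and let $D$ be a digraph whose digon graph $M$ has maximum degree at most $\Delta$. Suppose that for every separation $(X,S,Y)$ there are at least $2q-|S|$ arcs from $X$ to $Y$. Then one arc can be deleted from each digon so that every separation with no remaining arc from $X$ to $Y$ satisfies $(\Delta+1)|S|\ge q$.

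*Proof.* Let $D_0$ consist of the arcs lying in no digon. For $X\subseteq V$, let $N(X)$ be the set of vertices outside $X$ that receive an arc of $D_0$ from $X$. Let $e(X)$ and $d(X)$ be the numbers of edges of $M$ with at least one end, and with exactly one end, in $X$. The functions $e(X)$ and $|N(X)|$ are submodular, and hence so is
$$\varphi(X)=e(X)+|N(X)|-q-\Delta|X| .$$
For $Z\subseteq V$, let $\tau(Z)$ be the minimum of $\sum_i\varphi(X_i)$ over all families of disjoint nonempty subsets $X_i$ of $Z$. The empty family is allowed. Clearly $\tau$ is nonincreasing.

*The function $\tau$ is submodular.* List together the members of optimal families for $Z$ and $Z'$. While two members intersect and neither contains the other, replace them by their intersection and union. This does not increase the sum of $\varphi$, and it preserves the number of members containing each vertex. The process ends because $\sum|X_i|^2$ increases.

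In the final list, any two members are nested or disjoint. Each vertex lies in at most two members, and lies in two only if it belongs to $Z\cap Z'$. Taking one copy of each maximal member gives a disjoint family in $Z\cup Z'$. The remaining members form a disjoint family in $Z\cap Z'$. Thus
$$\tau(Z\cup Z')+\tau(Z\cap Z')\le\tau(Z)+\tau(Z').$$

Let $Z^\circ$ be the set of vertices of $Z$ all of whose out-neighbours in $D_0$ lie in $Z$. Then
$$(Z\cap Z')^\circ=Z^\circ\cap Z'^\circ,\qquad (Z\cup Z')^\circ\supseteq Z^\circ\cup Z'^\circ .$$
Since $\tau$ is submodular and nonincreasing, the integer-valued function
$$c(Z)=\Delta|Z|+\tau(Z^\circ)$$
is submodular. We seek an orientation of $M$ whose in-degree vector $\mu$ satisfies
$$\mu(Z)\le c(Z)\qquad(\emptyset\ne Z\subsetneq V). \tag{3}$$

*The vector $\mu(v)=\deg_M(v)/2$ satisfies (3).* Let $Z\ne V$ and $\emptyset\neq X\subseteq Z^\circ$. Then $X\cup N(X)\subseteq Z$, so $Y=V\setminus(X\cup N(X))$ is nonempty. Every arc from $X$ to $Y$ lies in a digon. The hypothesis, applied to $(X,N(X),Y)$, gives $d(X)\ge2q-|N(X)|$. Hence
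$$\mu(X)=e(X)-\tfrac12d(X)\le e(X)+|N(X)|-q=\varphi(X)+\Delta|X| .$$
Sum this over a family attaining $\tau(Z^\circ)$, and use $\mu(v)\le\Delta$ for the other vertices of $Z$. This proves (3).

*Some orientation satisfies (3).* Fix any orientation of $M$, with in-degree vector $\mu_0$. For a vector $y$ on its arcs, put
$$\mu_y(Z)=\mu_0(Z)+y(\text{arcs leaving }Z)-y(\text{arcs entering }Z).$$
For $y\equiv1/2$ this is the vector just considered. For a $0$–$1$ vector $y$, it is the in-degree vector obtained by reversing the arcs with $y=1$. So (T2), applied to $c-\mu_0$, gives an orientation whose in-degree vector $\mu$ satisfies (3).

Keep this orientation of $M$ together with $D_0$. Let $(X,S,Y)$ be a separation with no remaining arc from $X$ to $Y$, and put $Z=X\cup S$. Then $X\subseteq Z^\circ$ and $N(X)\subseteq S$. Every edge of $M$ meeting $X$ has its head in $Z$. Therefore
$$e(X)\le\mu(Z)\le\Delta|Z|+\varphi(X)\le e(X)+(\Delta+1)|S|-q ,$$
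which proves the lemma. ∎

### Proof of Theorem 1

Put
$$r=20k,\qquad\lambda=12r+1,\qquad W=\lambda r,\qquad K=10W+4 .$$
Then $K=48000k^2+200k+4\le50000k^2$. Let $(V,E)$ be a $K$-strong digraph, and choose any set $R$ of $r$ vertices. Let $w=\lambda$ on $R$ and $w=1$ elsewhere. Thus $w(R)=W$ and $s=W$.

**Step 1: reserve stars.** Apply (T1) to the digon graph and keep all arcs outside digons. This gives an oriented arc set $O\subseteq E$ with all in- and out-degrees at least $K/2$. Every arc of $E\setminus O$ is the reverse of an arc of $O$.

Apply Lemma 7 to the digraph and to its reverse. We obtain $A_1,A_2\subseteq E\setminus O$ such that $O\cup A_1$ and $(O\cup A_2)^{-1}$ are $w$-covers, and
$$d_{A_1}^+(v)\le W,\qquad d_{A_1}^-(v)\le\tfrac{2W}Kd_O^+(v)+2W+2,$$
$$d_{A_2}^-(v)\le W,\qquad d_{A_2}^+(v)\le\tfrac{2W}Kd_O^-(v)+2W+2 .$$
Let $D_1=O\cup A_1\cup A_2$, and let $H$ be the set of arcs of $D_1$ lying in no digon of $D_1$. An arc of $O$ belongs to $H$ unless its reverse lies in $A_1\cup A_2$. Hence
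$$d_H^+(v)\ge d_O^+(v)-d_{A_1}^-(v)-d_{A_2}^-(v)\ge\Bigl(1-\frac{2W}K\Bigr)\frac K2-3W-2=W .$$
Symmetrically, $d_H^-(v)\ge W$.

**Step 2: make the tails distinct.** Both $D_1$ and $D_1^{-1}$ are $w$-covers. Choose minimal sets $F_1\subseteq D_1\setminus H$ and $F_2\subseteq(D_1\setminus H)^{-1}$ such that
$$E_1=H\cup F_1\qquad\text{and}\qquad E_2=H^{-1}\cup F_2$$
are $w$-covers. For a pair $P=(\{v\},S)$, each of $H$ and $H^{-1}$ has at least $W-|S|\ge p(P)$ arcs in $\delta(P)$. Lemma 5(b) therefore gives
$$d_{F_1}^+(v)\le1\quad\text{and}\quad d_{F_2}^+(v)\le1\qquad(v\in V).$$

**Step 3: bound the degree of the digon graph.** By (2), each $\frac1\lambda\mathbf 1_{E_i}$ is a unit cover. Take $B_1,B_2$ from Lemma 8, and put
$$D_2=B_1\cup B_2^{-1}\subseteq D_1 .$$
Fix $v$, and suppose that $u$ and $v$ span a digon of $D_2$. Neither arc of this digon lies in $H\cup H^{-1}$. There are two cases.

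- If $vu\in B_1\cup B_2$, then $vu\in F_1\cup F_2$. By Step 2, this holds for at most two vertices $u$.
- Otherwise, $vu\in D_2$ forces $uv\in B_2$, and $uv\in D_2$ forces $uv\in B_1$. By Lemma 8, this holds for at most two vertices $u$.

So the digon graph of $D_2$ has maximum degree at most $4$.

**Step 4: orient the digons.** Let $(X,S,Y)$ be a separation, and let $m$ be the number of arcs of $D_2$ from $X$ to $Y$. The cover $B_1$, at the pair $(X,S)$, gives $m\ge|R\setminus X|-|S|$. The cover $B_2$, at the pair $(Y,S)$, gives $m\ge|R\setminus Y|-|S|$. Since $|R\setminus X|+|R\setminus Y|\ge r$, we obtain $m\ge10k-|S|$.

Lemma 9, with $q=5k$ and $\Delta=4$, now gives a spanning $k$-strong oriented subdigraph. ∎

## 5. A linear bound for graphs

The quadratic loss in Theorem 1 comes only from Lemma 8. For graphs we avoid it by using a matroid.

Let $|V|=n$, fix a set $R$ of $r$ roots, and put $\eta(v)=|R\setminus\{v\}|$. Thus
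$$\eta(X)=r|X|-|R\cap X|,\qquad \eta(V)=r(n-1).$$
For a positive integer $\lambda$, call an oriented arc set $I$ a *$\lambda$-frame* if it has the following properties.

- **(F1)** $|I|=r(n-1)$.
- **(F2)** $d_I^+(v)\le\eta(v)+\lambda$ for every $v$.
- **(F3)** For every pair $(X,S)$, at most $r(|X|-1)+|S|$ arcs of $I$ have their tail in $X$ and their head in $X\cup S$.

**Lemma 10.** Let $G$ be a $K$-connected graph on $V$, where $K=(8t+2)r+2$. Then $G$ has $t$ edge-disjoint spanning subgraphs that can be oriented as $2t$-frames.

*Proof.* Put $\lambda=2t$ and $w\equiv\lambda$, so that $W=2tr$ and $s=r$.

*Reserving stars.* Replace each edge of $G$ by a digon and apply Lemma 7 with $O=\emptyset$. This gives a $w$-cover $A$. At a vertex of degree $d\ge K$, the number of edges of $G$ that underlie no arc of $A$ is at least
$$d-\frac{2W}Kd-2r-2-W\ge K-3W-2r-2=2tr .$$
By (T1), these unused edges can be oriented with all out-degrees at least $tr$. From the resulting arcs, choose disjoint sets $H_1,\dots,H_t$ with $d_{H_i}^+(v)=\eta(v)$ for all $i$ and $v$.

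For each $i$, choose a minimal $F_i\subseteq A$ such that $\lambda\mathbf 1_{H_i}+\mathbf 1_{F_i}$ is a $w$-cover. For $P=(\{v\},S)$ we have
$$\lambda|H_i\cap\delta(P)|\ge\lambda(\eta(v)-|S|)=p(P).$$
So Lemma 5(b) gives $d_{F_i}^+(v)\le\lambda$. Thus every subset of $E_i=H_i\cup F_i$ satisfies (F2). By (2), the vector
$$x_i=\mathbf 1_{H_i}+\tfrac1\lambda\mathbf 1_{F_i}$$
is a unit cover.

*A matroid.* For an arc set $Z$, let $T(Z)$ be its set of tails and $V(Z)$ its set of ends. Put
$$\beta(Z)=(r-1)|T(Z)|+|V(Z)|-r .$$
This function is nondecreasing, submodular, and positive on nonempty sets. Let $\mathcal M$ be the matroid given by (T3). Its independent sets satisfy (F3). Taking $X=V$ shows that they have size at most $r(n-1)$. We claim that
$$\operatorname{rk}_{\mathcal M}(Z)+x_i(E_i\setminus Z)\ge r(n-1)\qquad(Z\subseteq E_i). \tag{4}$$

Take a partition $Z_0,Z_1,\dots,Z_m$ attaining the rank of $Z$ in (T3), with $m$ minimal. If two of $Z_1,\dots,Z_m$ shared a tail, merging them would not increase the sum of $\beta$. So the sets $X_j=T(Z_j)$, for $1\le j\le m$, are disjoint. With $S_j=V(Z_j)\setminus X_j$, we have
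$$\beta(Z_j)=r(|X_j|-1)+|S_j| .$$
Add pairs of the form $(\{v\},\emptyset)$ until the sets $X_j$ partition $V$. For the added pairs, the expression $r(|X_j|-1)+|S_j|$ is zero.

The sets $E_i\cap\delta(X_j,S_j)$ are pairwise disjoint and avoid $Z_1\cup\dots\cup Z_m$. Since $x_i\le1$ and $x_i$ is a unit cover,
$$|Z_0|+x_i(E_i\setminus Z)\ge\sum_j\bigl(r-|R\cap X_j|-|S_j|\bigr).$$
Adding $\sum_j\bigl(r(|X_j|-1)+|S_j|\bigr)$ to both sides proves (4).

*Choosing disjoint bases.* Consider two matroids on $E^*=\{(i,a):1\le i\le t,\ a\in E_i\}$. The first is the direct sum of the restrictions $\mathcal M|E_i$. The second is the partition matroid that allows at most one element lying over each edge of $G$.

Give $(i,a)$ the weight $x_i(a)$. An edge underlying an arc of some $H_i$ carries just one element, of weight $1$. Any other edge carries at most $2t$ elements, each of weight $1/(2t)$. So the rank of any set in the second matroid is at least its weight.

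By (4) and (T4), there is a common independent set of size at least $tr(n-1)$. Its $t$ parts $I_i\subseteq E_i$ each have size at most $r(n-1)$, so each has exactly this size. They satisfy (F1)–(F3), and together they use each edge of $G$ at most once. ∎

### Proof of Theorem 3

Put $\lambda=2t$ and $r=(\lambda+2)(k-1)+1$. Then $(8t+2)r+2\le(8t+2)(2t+2)k$, so Lemma 10 applies. It suffices to show that the underlying graph of a $\lambda$-frame $I$ is $k$-connected.

Let $(X,S,Y)$ be a separation with no arc of $I$ between $X$ and $Y$ in either direction. Count the arcs of $I$ by their tails, using (F3) for $(X,S)$ and $(Y,S)$, and (F2) on $S$. This gives
$$r(n-1)\le r(|X|-1)+r(|Y|-1)+2|S|+(r+\lambda)|S|=r(n-2)+(\lambda+2)|S| .$$
Hence $(\lambda+2)|S|\ge r$, and so $|S|\ge k$.

For the last assertion of the theorem, take $t=2$ and a spanning tree of one of the two subgraphs. ∎

To obtain a highly connected orientation, we correct the out-degrees of a frame while reversing only a few arcs out of each vertex.

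**Lemma 11.** Every $\lambda$-frame $I$ has a reorientation $I'$ such that every pair $(X,S)$ with $I'\cap\delta(X,S)=\emptyset$ satisfies
$$(\lambda+2)|S|\ge|R\setminus X| .$$

*Proof.* Put $\sigma(v)=d_I^+(v)-\eta(v)$. Then $\sigma(V)=0$ and $\sigma(v)\le\lambda$. For disjoint $X,S\subseteq V$, let $m(X,S)$ be the number of arcs of $I$ from $X$ to $V\setminus(X\cup S)$. By (F3) and $\eta(X)\ge r(|X|-1)$,
$$\sigma(X)\le|S|+m(X,S). \tag{5}$$
This also holds when $X$ is empty.

Build a network with two nodes $v,v'$ for each vertex $v$. Give $v$ supply $\sigma(v)$ and $v'$ supply $0$. Add an arc $vv'$ of capacity $\lambda+1$ for each vertex, and an arc $u'v$ of capacity $1$ for each $uv\in I$.

For a node set $Z$, put
$$X=\{v:v\in Z,\ v'\in Z\},\qquad S=\{v:v\in Z,\ v'\notin Z\}.$$
By (5), the supply of $Z$ is
$$\sigma(X)+\sigma(S)\le m(X,S)+(\lambda+1)|S| .$$
The right-hand side is at most the capacity leaving $Z$. So (T5) gives an integer flow. Let $C$ be the set of arcs $uv\in I$ for which $u'v$ carries flow. Then
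$$d_C^+(v)-d_C^-(v)=\sigma(v),\qquad d_C^+(v)\le\lambda+1 .$$
Reverse the arcs of $C$ to obtain $I'$. Now $d_{I'}^+(v)=\eta(v)$ for every $v$.

Let $(X,S)$ be a pair with $I'\cap\delta(X,S)=\emptyset$. Each arc of $I'$ with tail in $X$ arises either from an arc of $I$ with tail in $X$ and head in $X\cup S$, or from an arc of $C$ with tail in $S$. By (F3),
$$r|X|-|R\cap X|=\eta(X)\le r(|X|-1)+|S|+(\lambda+1)|S| .$$
Rearranging proves the lemma. ∎

### Proof of Theorem 2

Take $t=2$ and $r=12k-11$, so that $18r+2\le216k$. Lemma 10 gives two edge-disjoint $4$-frames. Let $I_1',I_2'$ be their reorientations from Lemma 11. Orient the graph so that it contains $I_1'\cup(I_2')^{-1}$, and orient all other edges arbitrarily.

Let $(X,S,Y)$ be a separation with no arc from $X$ to $Y$. Then $I_1'\cap\delta(X,S)$ and $I_2'\cap\delta(Y,S)$ are empty. Lemma 11 gives
$$6|S|\ge|R\setminus X|\qquad\text{and}\qquad6|S|\ge|R\setminus Y| .$$
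Adding these yields $12|S|\ge r=12k-11$. Thus $|S|\ge k$, and the orientation is $k$-strong. ∎
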